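\documentclass[reqno,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,a4wide}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Rs}{\mathbb R^3_*}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\Leb}{\mathscr L^3}
\newcommand{\mass}{\mathfrak m}
\newcommand{\mc}{\mathfrak m_{\rm c}}
\newcommand{\fc}{f_{\rm c}}
\newcommand{\sfB}{\mathsf B}
\newcommand{\sfS}{\mathsf S}
\newcommand{\sfj}{\mathsf j}
\newcommand{\sfq}{\mathsf q}
\newcommand{\sfr}{\mathsf r}
\newcommand{\cA}{\mathcal A}
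\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{\mathrm d}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{\bf From the ideal Bose gas to measure valued solutions\\ of the Kaniadakis--Quarati equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derive the three-dimensional Kaniadakis--Quarati equation for bosons from a particle system, globally in time and through its singularities. The particle system is the nearest neighbour heat bath dynamics of the ideal Bose gas. No symmetry or smallness is assumed.

The empirical velocity distribution converges to a measure made of a density and a Dirac mass at the origin. The weight of the Dirac mass is the limit of the normalized occupation number of the ground state, both while the condensate grows and while it evaporates. To identify the limit we prove that measure valued solutions are unique and depend contractively on their data.

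Above the critical mass the particle system condenses in finite macroscopic time, and this time is bounded explicitly by the initial mass and energy.
\end{abstract}

\noindent{\em Keywords}: Bose--Einstein condensation, hydrodynamic limit, superlinear drift, measure valued solutions, continuation beyond blow-up, monotone coupling.

\section{Introduction}

The subject of this paper is the Kaniadakis--Quarati equation \cite{KQ}
\begin{equation}\label{KQ}
\partial_t f=\Delta f+\dv\big(v\,h(f)\big),\qquad h(s):=s(1+s),\qquad v\in\R^3,\tag{1.KQ}
\end{equation}
and its derivation from a system of particles, before and after the solution becomes singular. The equilibria of \eqref{KQ} are the Bose--Einstein distributions. The largest of them has finite mass:
\begin{equation}
\fc(v):=\frac1{e^{|v|^2/2}-1},\qquad \mc:=\int_{\R^3}\fc\,\d v<+\infty .
\end{equation}
Any mass in excess of $\mc$ is expected to condense at $v=0$.

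The particles form an ideal Bose gas in a periodic box of side $2\pi N$. Its modes are the points $x\in\Z^3$, and the mode $x$ has velocity $x/N$ and energy $|x|^2/(2N^2)$. A configuration $\eta$ lists the occupation numbers $\eta(x)\in\{0,1,\dots\}$. We write a nearest neighbour bond as $b=(x,y)$ with $|x|<|y|$, and set
\[
\eps_b:=\frac{|y|^2-|x|^2}{2N^2},\qquad n_b:=\eta(x)+\eta(y).
\]
At rate $2N^2$ each bond is brought to thermal equilibrium at unit temperature, its number of particles being kept fixed:
\begin{equation}\label{HB}
(\eta(x),\eta(y))\ \longrightarrow\ (n_b-j,\,j)\quad\text{with probability proportional to } e^{-\eps_b j},\quad 0\le j\le n_b. \tag{1.HB}
\end{equation}
The Gibbs states of the ideal Bose gas are reversible for this dynamics. We will prove that, uniformly on bounded time intervals,
\begin{equation}\label{emp}
\pi^N_t:=\frac1{N^3}\sum_x\eta_t(x)\,\delta_{x/N}\ \longrightarrow\ f_t\Leb+a_t\delta_0,
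\qquad a^N_t:=\frac{\eta_t(0)}{N^3}\ \longrightarrow\ a_t ,
\end{equation}
where $f_t\Leb+a_t\delta_0$ is the unique measure valued solution of \eqref{KQ}.

\paragraph{Critical mass and continuation beyond blow-up.}
Fornaro, Lisini, Savar\'e and Toscani \cite{FLST} single out a basic problem for equations with a critical mass: to show that a condensate appears, and then to follow it. Motivated by \eqref{KQ}, they build a theory of measure valued solutions for a one-dimensional substitute with linear drift and bounded diffusion nonlinearity. They observe that the distributional equation does not determine the solution, and add a condition which makes the density infinite wherever a singular part sits. In their model, however, bounded data stay bounded at finite times if the drift is Lipschitz.

For \eqref{KQ}, blow-up of large data was proved in \cite{Toscani}, whereas in two dimensions solutions remain regular \cite{CCLR}. A one-dimensional version with superlinear drift was continued uniquely beyond blow-up in \cite{CHR}. The work closest to ours on the equation is by \textsc{Hopf} \cite{Hopf}. She obtains global measure valued solutions of \eqref{KQ} as limits of a regularization and, for isotropic data, determines their singular profile and their long time behaviour. She leaves open the uniqueness of solutions and the long time behaviour of general anisotropic data. Recent results on related equations can be found in \cite{APT,BFZ}. Condensation has also been proved for other kinetic equations, see for instance \cite{BSP,EV,Lu}.

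\paragraph{A microscopic setting for condensation.}
To our knowledge, \eqref{KQ} has not been obtained before as the hydrodynamic limit of a particle system with local interactions, and in particular not beyond blow-up. There are two obstacles. First, the particle current is quadratic in the occupation numbers, while the Bose--Einstein entropy controls only their first power. This difficulty is familiar from the Kipnis--Marchioro--Presutti model \cite{KMP,BGL}, whose dual process is \eqref{HB} with $\eps_b=0$. For the related difficulties of condensing zero range processes see \cite{LS}. Second, the condensate occupies a single mode and exchanges particles with the gas through all the scales $1\le|x|\le N$, where the occupation numbers are of order $N^2/|x|^2$.

Our starting point is that \eqref{HB} preserves order, an instance of \textsc{Efron}'s theorem \cite{Efron}. The use of order preserving couplings in hydrodynamic limits is classical \cite{Rez,KL}. Three new estimates carry the proof.
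\begin{enumerate}
\item The difference between two coupled systems is absorbed by the ground state, if the larger system lies above the critical Gibbs state (Theorem \ref{thm:abs}). This estimate covers all scales at once.
\item Supersolutions of \eqref{KQ} control the particle system, and make its current uniformly integrable (Theorem \ref{thm:barrier}). We evaluate the consistency error under an explicit product measure and propagate it by $\ell^1$ contraction. This idea comes from \textsc{Marahrens, Menegaki} and \textsc{Mouhot} \cite{MMM}.
\item Kato's inequality holds across the singularity (Proposition \ref{prop:contr}). We show that solutions are almost isotropic near the origin, and then use a counting argument in the spirit of the lap number \cite{Matano}.
\end{enumerate}
Local equilibrium away from the origin is obtained by the entropy method of \cite{GPV}.

\paragraph{Plan of the paper.}
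Section \ref{sec:main} contains the notion of solution and the statements. The estimates for the particle system are proved in Section \ref{sec:tools}. Section \ref{sec:proofs} contains the proofs of the main results: uniqueness (\S\ref{ss:uniq}), identification of the limit (\S\ref{ss:limit}), existence and convergence (\S\ref{ss:conv}), and asymptotic behaviour (\S\ref{ss:asy}).

\section{Definitions and main results}\label{sec:main}

We write $r=|v|$ and $\Rs=\R^3\setminus\{0\}$. We denote by $\mathscr X$ the set of finite nonnegative measures $f\Leb+a\delta_0$, endowed with the total variation norm $\|\cdot\|$. Narrow convergence is metrized by the bounded Lipschitz distance $\mathsf d$.

\subsection{Condensate solutions to \eqref{KQ}}

\begin{definition}[Condensate solutions]\label{def:sol}
A narrowly continuous curve $\rho_t=f_t\Leb+a_t\delta_0\in\mathscr X$, $t\in[0,T]$, is a condensate solution if its total mass is constant and
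\begin{subequations}
\begin{gather}
|v|^2f\ \text{ is bounded, and $f$ solves \eqref{KQ} in }\mathscr D'\big((0,T)\times\Rs\big),\label{sol1}\\
\lim_{v\to0}|v|^2f_t(v)=2\quad\text{locally uniformly in }\{t\in(0,T]:a_t>0\}.\label{sol2}
\end{gather}
\end{subequations}
\end{definition}

By \eqref{sol1} the density is smooth for $t>0$, $v\ne0$, and $t\mapsto a_t$ is continuous.

\begin{remark}[The role of the condition at the origin]
Without \eqref{sol2} one could add a constant Dirac mass to any smooth solution. Condition \eqref{sol2} plays the role of the generalized continuous density of \cite{FLST}. The isotropic solutions constructed in \cite{Hopf} satisfy Definition \ref{def:sol}, by Proposition 1.1, Theorem 1.2 and Remark 1.8(a) there. We do not use this fact.
\end{remark}

\begin{theorem}[Well-posedness]\label{thm:wp}
There is a unique semigroup $\sfS_t:\mathscr X\to\mathscr X$ with the following properties.
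\begin{enumerate}
\item[(i)] $\sfS_t$ preserves mass and order, and $\|\sfS_t\rho_0-\sfS_t\rho_0'\|\le\|\rho_0-\rho_0'\|$.
\item[(ii)] If $\rho_0\in\mathscr X$ and $(1+|v|)^3f_0$ is bounded, then $\sfS_t\rho_0$ is a condensate solution on every $[0,T]$.
\end{enumerate}
Every condensate solution satisfies $\rho_t=\sfS_t\rho_0$.
\end{theorem}

\subsection{The hydrodynamic limit}

\begin{theorem}[Convergence of the particle system]\label{thm:hydro}
For each $N$ let $\eta_t$ be the process \eqref{HB}, started from a possibly random configuration with finitely many particles. Assume that $\mathsf d(\pi^N_0,\rho_0)\to0$ in probability for some $\rho_0\in\mathscr X$, and that
\begin{equation}\label{UI0}
\lim_{K\to\infty}\limsup_{N\to\infty}\ \E\Big[\frac1{N^3}\sum_{x\ne0}(\eta_0(x)-K)_+\Big]=0 .
\end{equation}
Write $\sfS_t\rho_0=f_t\Leb+a_t\delta_0$. Then, with the notation \eqref{emp}, for every $T>0$
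\[
\sup_{t\le T}\Big(\mathsf d\big(\pi^N_t,\sfS_t\rho_0\big)+|a^N_t-a_t|\Big)\longrightarrow0\qquad\text{in probability.}
\]
\end{theorem}

\begin{remark}[Scope]
Condition \eqref{UI0} allows for independent geometric or Poisson occupation numbers with any integrable profile, and for bounded deterministic configurations. An initial condensate may be added to either.

Theorem \ref{thm:hydro} concerns the heat bath dynamics. The process in which single particles jump at rates proportional to $\eta(x)(1+\eta(y))$ has the same Gibbs states and formally the same limit. It does not preserve order, and our proof does not cover it.
\end{remark}

\subsection{Critical mass and asymptotic behaviour}

\begin{corollary}[Condensation in finite time]\label{cor:cond}
If $\rho_0\in\mathscr X$ has mass $\mass>\mc$, then
\[
\big\|\sfS_t\rho_0-\fc\Leb-(\mass-\mc)\delta_0\big\|\to0\qquad\text{as }t\to+\infty .
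\]
If moreover $\mathfrak e:=\frac12\int|v|^2f_0\,\d v$ is finite, then in the setting of Theorem \ref{thm:hydro}
\begin{equation}\label{condtime}
\lim_{N\to\infty}\frac{\eta_t(0)}{N^3}=a_t\ \ge\ \mass-\mc-\frac{\mathfrak e}{t}\qquad\text{for every }t>0 .
\end{equation}
\end{corollary}

\begin{example}[A quench]
Start from the grand canonical Gibbs state with temperature $\vartheta>1$ and chemical potential $-\alpha<0$. Its profile is bounded and $a_0=0$. Its mass tends to $\vartheta^{3/2}\mc$ as $\alpha\downarrow0$, so it is supercritical for small $\alpha$. By \eqref{condtime} the ground state is macroscopically occupied at all times $t>\mathfrak e/(\mass-\mc)$.
\end{example}

\section{Monotone coupling and estimates for the particle system}\label{sec:tools}

We fix $T>0$ and take $N$ large. The generator is $L=2N^2\sum_b(\Pi_b-1)$, where $\Pi_b$ is the Markov kernel \eqref{HB}. For a function $\phi$ on $\Z^3$ and $b=(x,y)$ we set $\nabla_b\phi=\phi(y)-\phi(x)$, and $\triangle\phi(x)=\sum_{|z|=1}(\phi(x+z)-\phi(x))$. A function on $\R^3$ is regarded as the function $x\mapsto\phi(x/N)$.

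\subsection{The coupling}

Let $\eps\ge0$, $\sfq=e^{-\eps}$, and let $U_1,U_2,\dots$ be independent and uniform in $(0,1)$. We use a $\sfq$-analogue of P\'olya's urn (cf.\ \cite{GO}):
\[
J_n=I_1+\dots+I_n,\qquad I_{n+1}=\1\{U_{n+1}\le\mathsf p(n,J_n)\},\qquad
\mathsf p(n,j)=\frac{\sfq^{n+1-j}+\dots+\sfq^{n+1}}{1+\sfq+\dots+\sfq^{n+1}} .
\]
By induction, $\P(J_n=j)$ is proportional to $\sfq^j$ for $0\le j\le n$. For $\eps>0$ the limit $J_\infty$ is geometric.

Since $\mathsf p$ increases with $j$, each $I_i$ is a nonincreasing function of $(U_k)_k$. Since $\mathsf p(n,j)\le\frac{j+1}{n+2}$, we have $I_i\le I_i^0$, where $I^0$ corresponds to $\eps=0$. The $I_i^0$ are the draws of P\'olya's urn, that is, Bernoulli variables with a common uniformly distributed parameter. Hence $\E I_i^0=\frac12$ and $\Cov(I_i^0,I_k^0)\ge\frac1{12}$.

A direct computation gives $\E J_n=\frac n2-\sfB_\eps(n)$, where
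\[
\sfB_\eps(n)=\tfrac{n+1}2\coth\tfrac{(n+1)\eps}2-\tfrac12\coth\tfrac\eps2 .
\]
The function $s\coth s=1+s^2/3+O(s^4)$ is convex, with derivative comparable to $\min(s,1)$. So $\sfB_\eps$ is convex and increasing, $\sfB_\eps(0)=0$, and for integer $n$
\begin{equation}\label{B}
\sfB_\eps(n)\asymp n\min(1,\eps n),\qquad \sfB_\eps'(n)\le C\min(1,\eps(n+1)),\qquad
\sfB_\eps(n)=\frac{\eps\,n(n+2)}{12}\big(1+O(\eps^2(n+1)^2)\big).
\end{equation}
With $\sfB_b=\sfB_{\eps_b}$ we obtain
\begin{equation}\label{lin}
N^{-2}L\sum_x\phi\,\eta=\sum_x\eta\,\triangle\phi-2\sum_b\sfB_b(n_b)\nabla_b\phi .
\end{equation}
Every $x\neq0$ is the lower endpoint of a \emph{steep} bond, meaning a bond with $\eps_b\ge|x|/(2N^2)$.

We run all processes with the same clocks, and with the same urn at each ring of a clock, setting $j=J_{n_b}$ in \eqref{HB}. Both $J_n$ and $n-J_n$ are nondecreasing in $n$. Therefore \emph{the coupling preserves order and does not increase the $\ell^1$ distance}.

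We also allow \emph{reservoir configurations}, which have $\eta(0)=\infty$ and finitely many other particles. On a bond $(0,y)$ the new value of $\eta(y)$ is then $J_\infty$. Particles enter at bounded rate in geometric batches, so their number has finite moments and the process does not explode. Let $\nu_{\rm c}$ be the law of the reservoir configuration whose occupation numbers are independent and geometric with means $\fc(x/N)$. It is invariant under every $\Pi_b$. The letter $\xi$ will denote a reservoir process, started from $\nu_{\rm c}$ unless we condition on $\xi_0$.

Let $\eta\le\eta'$ be reservoir processes. Put $w=\eta'-\eta$ off the origin and $w(0)=0$, and call the units of $w$ \emph{discrepancies}. For $b=(x,y)$ with $x\neq0$ put $w_b=w(x)+w(y)$ and $D_b=\sfB_b(n_b')-\sfB_b(n_b)$. A bond at the origin destroys its discrepancies, and for such a bond we put $D_b=0$. If $\phi\ge0$ and $\phi(0)=0$, then
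\begin{equation}\label{linw}
N^{-2}L\sum_x\phi\,w\le\sum_xw\,\triangle\phi-2\sum_bD_b\nabla_b\phi .
\end{equation}
By convexity of $\sfB_b$, for bonds not meeting the origin,
\begin{equation}\label{Dlow}
D_b\ge w_b\,\sfB_b(k)/k\qquad\text{whenever }1\le k\le n_b' .
\end{equation}

\subsection{Absorption by the ground state}

We set
\[
p=\tfrac1{10},\quad \ell=\lceil\log^2N\rceil,\quad \sfr=N^{1/100},\quad
\cR=\{x:\sfr/2\le|x|\le N/5\},\quad \omega_N(x)=|x/N|^p+N^{-1/20}.
\]
Let $P=1+\triangle/12$ be the lazy random walk and $\theta=P^\ell\1_{\{0\}}$, so that $\theta\le C\ell^{-3/2}$. We call $\xi$ \emph{good} if
\[
\xi(x)\le\ell\,\frac{N^2}{|x|^2}\quad\text{for }0<|x|\le N,\qquad
\theta*\xi(x)\ge1.9\,\frac{N^2}{|x|^2}\quad\text{for }x\in\cR ,
\]
and denote by $\tau$ the first time at which $\xi_t$ is not good.

Under $\nu_{\rm c}$ each of these inequalities fails with probability at most $e^{-c\ell}$. For the first this is the geometric tail. For the second, use that $\fc\ge1.98/r^2$ for $r\le1/5$, together with the bound $\P(\sum X_i\le\sum\E X_i-s)\le\exp(-s^2/2\sum\E X_i^2)$ for independent $X_i\geq0$. The expected number of relevant updates before time $T$ is $O(N^5)$, so stationarity gives
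\begin{equation}\label{tau}
\P(\tau\le T)\to0 .
\end{equation}

\begin{theorem}\label{thm:abs}
Let $\xi,\eta,\eta'$ be coupled reservoir processes with deterministic initial states such that $\eta\le\eta'$ and $\xi\le\eta'$. Then, with $C$ depending only on $T$,
\[
\E\int_0^{T\wedge\tau}\sum_{x\ne0}|x/N|^{p-2}\,w_t(x)\,\d t\le C\sum_x\omega_N(x)\,w_0(x).
\]
\end{theorem}

\begin{proof}
The drift of a discrepancy towards the origin is bounded below by the value of $\xi$ at its position. We construct a Lyapunov function in which this value is replaced by a local average. Throughout, $\xi$ is good, $\cW=\sum_{x\neq0}|x|^{p-2}w(x)$, and the symbols $o(1)$ are uniform in the configurations.

\emph{Step 1: the weight.} Let $\gamma(x)=|x|^{-2}$ and $\gamma(0)=4$. Then $\triangle\gamma\ge0$ off the origin. For $s=|x|^2\le2$ this is checked directly. For $s\ge3$, Jensen's inequality gives
\[
\sum_{|z|=1}\gamma(x+z)=\sum_{i=1}^3\frac{2(s+1)}{(s+1)^2-4x_i^2}\ge\frac{6(s+1)}{(s+1)^2-4s/3}\ge\frac6s .
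\]
Hence $\triangle(\gamma^2)\ge\sum_{b\ni x}(\nabla_b\gamma)^2\ge c|x|^{-6}$. The weight $\psi=|x|^p+\sfr^5(16-\gamma^2)$ vanishes at the origin, satisfies $\psi\le16N^p\omega_N$, and
\begin{equation}\label{lappsi}
\triangle\psi\le-|x|^{p-2}\quad(0<|x|\le\sfr),\qquad
\triangle\psi\le(1.1\,p+o(1))|x|^{p-2}\quad(|x|>\sfr).
\end{equation}
Since $\nabla_b(\gamma^2)\le0$, inequality \eqref{linw} yields
\begin{equation}\label{step1}
N^{-2}L\sum\psi w\le\sum w\,\triangle\psi-\cD,\qquad \cD:=2\sum_bD_b\nabla_b|\cdot|^p\ge0 .
\end{equation}
For $x\in\cR$ and $b\ni x$ we have $\eps_b(\xi(x)+1)=o(1)$ and $\nabla_b|\cdot|^p=(p+o(1))|x|^{p-2}N^2\eps_b$. Also $\sum_{b\ni x}(N^2\eps_b)^2\ge2|x|^2$. So \eqref{Dlow} with $k=\xi(x)$ and \eqref{B} give
\begin{equation}\label{Dxi}
\cD\ge\Big(\frac p3-o(1)\Big)\sum_{x\in\cR}\frac{|x|^p}{N^2}\,w(x)\xi(x).
\end{equation}

\emph{Step 2: averaging $\xi$.} Let $g=\frac1{24}\sum_{m<\ell}P^m\1_{\{0\}}$, so that $2\triangle g=\theta-\1_{\{0\}}$, and let $k=g+\frac{1-\theta(0)}{24}\1_{\{0\}}$. By cubic symmetry $k(0)-k(z)=\kappa:=\frac{1-\theta(0)}8$ for $|z|=1$, and
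\begin{equation}\label{kernel}
2\triangle k+\kappa\Big(8\cdot\1_{\{0\}}-\frac23\1_{\{|z|=1\}}\Big)=\theta-\frac{1+\theta(0)}2\1_{\{0\}} .
\end{equation}
Choose $0\le\chi\le1$ supported in $\cR$, equal to $1$ for $\sfr\le|x|\le N/10$, with increments $O(1/|x|)$. Define
\[
\beta(x)=0.6\,p\,\chi(x)\frac{|x|^p}{N^2},\qquad \Gamma(x,y)=\beta(x)k(y-x),\qquad Q_1=\sum_{x,y}\Gamma(x,y)w(x)\xi(y).
\]

First let $L^0$ be the generator of $(w,\xi)$ obtained by using $I^0$ in place of $I$. An update of $b=(x,y)$ then changes $w(y)$ and $\xi(y)$ by amounts with means $-\frac12\nabla_bw$ and $-\frac12\nabla_b\xi$. Their covariance is at least $w_b(\xi(x)+\xi(y))/12$. Since $Q_1$ is bilinear,
\[
N^{-2}L^0Q_1\ge\sum_{x,y}w(x)\xi(y)(\triangle_x+\triangle_y)\Gamma
+2\kappa\sum_{b=(x,y)}(\beta(x)+\beta(y))\Big[\frac{w_b(\xi(x)+\xi(y))}{12}+\frac{\nabla_bw\,\nabla_b\xi}4\Big].
\]
If we neglect the increments of $\beta$, the coefficient of $w(x)\xi(x+z)$ on the right is $\beta(x)$ times the left hand side of \eqref{kernel}. The increments of $\beta$ are $O(|x|^{p-1}N^{-2})$, and $\sum_zk(z)\le\ell$. Their contribution is therefore at most $C\ell^2\sum_{|x|\ge\sfr/3}|x|^{p-3}w=o(1)\cW$.

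Next we compare $L$ with $L^0$. Since $I_i\le I_i^0$, the true update is obtained from the previous one by moving some discrepancies and some particles of $\xi$ from $y$ to $x$. Their expected numbers are $D_b$ and $\sfB_b(\xi(x)+\xi(y))$. Near $\cR$ the second number is at most $C\ell^2N^2|x|^{-3}$, so the moves of $\xi$ contribute at most $C\ell^3\sum_\cR|x|^{p-3}w=o(1)\cW$.

Moving one discrepancy changes $Q_1$ by at most $C\ell^2|x|^{p-2}$, and only if $b$ meets $\cR$. Put $M_x=N^2|x|^{-3/2}$ and call such a bond \emph{heavy} if $n_b'\ge2M_x$. By \eqref{B}, $D_b\le Cw_b$ for heavy bonds and $D_b\le C|x|^{-1/2}w_b$ for the others. Altogether
\begin{equation}\label{step2}
N^{-2}LQ_1\ge\sum_x\beta w\Big(\theta*\xi-\frac{1+\theta(0)}2\,\xi\Big)-o(1)\cW-C\ell^2\sum_{b=(x,y)\text{ heavy}}|x|^{p-2}w_b .
\end{equation}

\emph{Step 3: heavy bonds.} Let
\[
Q_2=\sum_{|x|\ge\sfr/3}|x|^{p-7/4}\,w(x)\,\1\{\eta'(x)\ge M_x\}.
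\]
The events $\{I_i=0\}$ and $\{J_{n'_b}\le n_b'/2\}$ are increasing in $(U_k)_k$, and each has probability at least $\frac12$. By Harris' inequality their intersection has probability at least $\frac14$. So, when a heavy bond $(x,y)$ is updated, each of its discrepancies ends at $x$, with $\eta'(x)\ge M_x$, with probability at least $\frac14$. Each site belongs to six bonds, whence
\begin{equation}\label{step3}
N^{-2}LQ_2\ge\frac12\sum_{b=(x,y)\text{ heavy}}|x|^{p-7/4}w_b-12\,Q_2 .
\end{equation}
If $\eta'(x)\ge M_x$, then by \eqref{Dlow} and \eqref{B} the steep bond at $x$ contributes at least $c|x|^{p-3/2}w(x)$ to $\cD$. Thus $Q_2\le C\sfr^{-1/4}\cD$.

\emph{Step 4: conclusion.} Let $Q=\sum\psi w-Q_1-Q_2$. Then $\frac12\sum\psi w\le Q\le\sum\psi w$, and this remains true after one more update. Combine \eqref{step1}, \eqref{step2} and \eqref{step3}. The heavy bonds in \eqref{step2} are absorbed by those in \eqref{step3}. By \eqref{Dxi}, $\frac{1+\theta(0)}2\sum\beta w\xi\le(0.9+o(1))\cD$. We are left with
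\[
N^{-2}LQ\le\sum_xw\,(\triangle\psi-\beta\,\theta*\xi)+o(1)\cW .
\]
Now $\beta\,\theta*\xi\ge1.14\,p|x|^{p-2}$ where $\chi=1$, and $|x|^{p-2}\le CN^{-2}\psi$ for $|x|\ge N/10$. With \eqref{lappsi} this gives $LQ\le-cN^2\cW+CQ$. Hence $e^{-Ct}Q_t+cN^2\int_0^te^{-Cs}\cW_s\,\d s$, stopped at $\tau$, is a nonnegative supermartingale. Take expectations and divide by $N^p$.
\end{proof}

\subsection{An upper barrier and integrability of the current}

We call a sequence of initial laws \emph{dominated} if two conditions hold, for some $M,R\ge1$. The number of particles is at most $CN^3$. Off the origin, the law is stochastically dominated by a product of geometric laws with means $M(1+|x/N|)^{-3}\1_{\{|x|\le RN\}}$. We set
\[
\sfj=(1+M)^2,\qquad \overline F(v)=\frac{2+\sfj\min(r,1)}{r^2},\qquad H_N(k)=k\min(k,N).
\]

\begin{theorem}\label{thm:barrier}
For dominated initial laws, every nonnegative $\phi\in C_{\rm c}(\Rs)$ and every compact $\cA\subset\Rs$,
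\begin{gather}
\lim_{N\to\infty}\E\int_0^T\Big(\pi^N_t(\phi)-\int\phi\,\overline F\,\d v\Big)_+\d t=0,\label{upper}\\
\lim_{K\to\infty}\limsup_{N\to\infty}\ \E\int_0^T\frac1{N^3}\sum_{x\in N\cA}H_N(\eta_t(x))\1\{\eta_t(x)>K\}\,\d t=0 .\label{UI}
\end{gather}
\end{theorem}

\begin{proof}
\emph{Step 1: a stationary profile.} Let $\delta>0$ be small. Choose a smooth function $\sfj_\delta(r)$ which vanishes outside $(\delta,R+1)$, increases on $[\delta,2\delta]$, equals $\sfj$ on $[2\delta,R]$, and decreases on $[R,R+1]$. Define a radial function $F$ by
\[
r^2\big(F'+r\,h(F)\big)=\sfj_\delta(r),\qquad F=\fc\ \text{ on }(0,\delta].
\]
Then $F\ge\fc$. The function $u=r^2F$ solves $u'=\sfj_\delta-u(u-2)/r-ru$. So $u'\le\sfj$ where $u\ge2$, and $u'<0$ where $u\ge2+\sfj$. It follows that $F\le\overline F$.

Moreover $F>M(1+r)^{-3}$ on $(0,R]$. This is clear on $(0,2\delta]$, and at a first contact point we would have $\sfj\le r^3h(F)\le M(1+M)$.

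Write $F=1/(e^{-\lambda}-1)$ and $\mu=\lambda+r^2/2$. Then $\mu$ is smooth, vanishes for $r\le\delta$, is constant for $r\ge R+1$, and
\begin{equation}\label{resid}
\dv\big(h(F)\nabla\mu\big)=\sfj_\delta'(r)/r^2 .
\end{equation}
Let $\nu$ be the law of the reservoir configuration with independent geometric occupation numbers of means $F(x/N)$. It dominates both $\nu_{\rm c}$ and the initial law.

\emph{Step 2: two observables.} Let $\Phi$ be smooth, radial and nondecreasing, zero near $0$, constant near infinity, with $\Phi'>0$ on $\cA$. Let $\Theta$ be one of
\[
\Theta_1=\Big(\sum_x\phi\,\eta-N^3\int\phi\,\overline F\Big)_+,\qquad
\Theta_2=2N^2\sum_b\big(\sfB_b(n_b)-\sfB_b(K)\big)_+\nabla_b\Phi ,
\]
and for reservoir configurations put $G_s(\eta)=\E_\eta\int_0^s\Theta(\eta_t)\,\d t$, $s\le T$. Both $\Theta$ and $G_s$ are nondecreasing in $\eta$. They grow at most linearly in the number of particles, and $\partial_sG_s=\Theta+LG_s$. Therefore the original process satisfies
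\begin{equation}\label{dual}
\E\int_0^T\Theta(\eta_t)\,\d t\le E_\nu G_T=T\,E_\nu\Theta+\int_0^TE_\nu[LG_s]\,\d s .
\end{equation}

For $\eta\le\eta'$ the increment of $\Theta_1$ is at most $\sum\phi w$. The increment of $\Theta_2$ is at most $2N^2\sum_bD_b\nabla_b\Phi$, and by \eqref{linw} its expected time integral is at most $\sum\Phi w_0+\E\int_0^T\sum w_t\,N^2|\triangle\Phi|\,\d t$. The number of discrepancies does not increase. So Theorem \ref{thm:abs} gives, for every $\xi\le\eta'$,
\begin{equation}\label{Lip}
0\le G_s(\eta')-G_s(\eta)\le C_0\sum_x w(x)\min\big(1,\,\omega_N(x)+\varpi(\xi)\big),\qquad \varpi(\xi):=\P_\xi(\tau\le T).
\end{equation}
Here $C_0$ does not depend on $N$, $K$ or $\delta$. We claim that
\begin{equation}\label{claim}
\limsup_{N\to\infty}N^{-3}\int_0^TE_\nu[LG_s]\,\d s\le4\pi\,\sfj\,C_0(2\delta)^p .
\end{equation}

Assume \eqref{claim} for the moment. Since $F\le\overline F$, we have $E_\nu\Theta_1=o(N^3)$, while $N^{-3}E_\nu\Theta_2\to0$ as $K\to\infty$, uniformly in $N$ and $\delta$. Letting $\delta\to0$ in \eqref{dual} proves \eqref{upper}. It also proves \eqref{UI}: by \eqref{B}, if $x\in N\cA$ and $\eta(x)\ge CK$, the steep bond at $x$ contributes at least $cH_N(\eta(x))$ to $\Theta_2$.

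It remains to prove \eqref{claim}. From now on constants may depend on $\delta$.

\emph{Step 3: the consistency error.} For $b=(x,y)$ put $\gamma_b=\nabla_b\mu$ and $s_b=\frac12\nabla_b\eta$. Let $Z_n(\eps)$ be the average of $e^{-\eps(j-n/2)}$ over $j=0,\dots,n$. Given $n_b$, the law of $\eta(y)$ under $\nu$ is that of \eqref{HB} with $\eps_b-\gamma_b$ in place of $\eps_b$. So the density of $\nu\Pi_b$ with respect to $\nu$ is
\[
\varrho_b=e^{-\gamma_bs_b}\,Z_{n_b}(\eps_b-\gamma_b)/Z_{n_b}(\eps_b).
\]
A summation by parts gives, for every $G$ of polynomial growth,
\begin{equation}\label{adj}
E_\nu[LG]=\sum_x\Cov_\nu(\mathsf R_x,G),\qquad
\mathsf R_x=N^2\eta(x)\triangle\mu(x)+2N^2\sum_{b=\{x,x+e_i\}}(\varrho_b-1+\gamma_bs_b).
\end{equation}
Only the $O(N^3)$ sites with $\delta/2\le|x/N|\le R+2$ contribute. If $n$ is the number of particles at $x$ and its neighbours, then $|\mathsf R_x|\le C(1+n)^2e^{Cn/N}$.

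We have $Z_n(\eps)=1+\frac12\eps^2\sigma(n)+O(\eps^4)$, where $\sigma(n)=n(n+2)/12$. So, as $x/N\to v$, the translate of $\mathsf R_x$ to the origin converges pointwise to
\[
\mathsf R^v=\eta(0)\Delta\mu+\sum_{i=1}^3\Big[(\partial_i\mu)^2\big(s_{b_i}^2+\sigma(n_{b_i})\big)-2v_i\,\partial_i\mu\;\sigma(n_{b_i})\Big],\qquad b_i=\{0,e_i\}.
\]
Under independent geometric laws of mean $m$, both $s_b^2$ and $\sigma(n_b)$ have mean $h(m)/2$. Thus $\mathsf R^v$ has mean $m\Delta\mu+h(m)\nabla\mu\cdot\nabla\lambda$. Applying $h(m)\partial_m$ gives its covariance with the number $n_\Lambda$ of particles in a large cube $\Lambda$. At $m=F(v)$, using $\nabla F=h(F)\nabla\lambda$ and \eqref{resid},
\begin{equation}\label{linresp}
\Cov(\mathsf R^v,n_\Lambda)=\dv\big(h(F)\nabla\mu\big)(v)=\sfj'_\delta(r)/r^2 .
\end{equation}

\emph{Step 4: $G_s$ hardly changes under an update.} Couple $\eta\sim\nu$ and $\xi\sim\nu_{\rm c}$ so that $\xi\le\eta$. Apply \eqref{Lip} to $\eta$ and to the configuration obtained by emptying the site $x$. The Efron--Stein inequality gives
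\[
\Var_\nu G_s\le C\sum_{x\ne0}E\big[\eta(x)^2(\omega_N(x)^2+\varpi(\xi)^2)\big]=o(N^4),
\]
uniformly in $s$. We used \eqref{tau}, the bound $\|\eta(x)\|_{L^4}\le CN^2/|x|^2$ for $|x|\le N$, and the Gaussian decay of $F$.

Let $\widetilde G=G_s-E_\nu G_s$. Emptying the sites on which $\mathsf R_x$ depends makes $\widetilde G$ independent of $\mathsf R_x$, and changes it by at most $C_0n$. Hence
\[
|\Cov_\nu(\mathsf R_x,\widetilde G)|\le C,\qquad |\Cov_\nu(\mathsf R_x,\widetilde G^2)|\le C\big(1+\|\widetilde G\|_{L^2(\nu)}\big)=o(N^2).
\]
Let $\cE_b(G)$ be the mean square change of $G$ when $b$ is updated from a configuration with law $\nu$. Then
\[
\frac{\d}{\d s}\Var_\nu G_s=-2N^2\sum_b\cE_b(G_s)+E_\nu[L\widetilde G^2]+2E_\nu[\widetilde G\,\Theta].
\]
The last two terms are $o(N^5)$, by \eqref{adj} and because $\|\Theta\|_{L^2(\nu)}\le CN^3$. Since $G_0=0$,
\begin{equation}\label{dirG}
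\int_0^T\sum_b\cE_b(G_s)\,\d s=o(N^3).
\end{equation}

\emph{Step 5: $G_s$ is locally affine.} Consider a sequence of sites $x$ with $x/N\to v\neq0$, and of $C_0$-Lipschitz functions $G$ for the $\ell^1$ distance, such that $\cE_{x+b}(G)\to0$ for each fixed bond $b$. Put $\alpha_x=E_\nu[G(\eta+\1_{\{x\}})-G(\eta)]$. We show that
\begin{equation}\label{affine}
\Cov_\nu(\mathsf R_x,G)-\alpha_x\,\sfj_\delta'(r)/r^2\to0 .
\end{equation}
For a centred cube $\Lambda$, condition $G-E_\nu G$ on the occupation numbers in $x+\Lambda$. The resulting functions are centred and $C_0$-Lipschitz. Along a subsequence they converge pointwise, for every $\Lambda$, to some $g_\Lambda$. By Jensen's inequality $g_\Lambda$ is invariant under moving a particle across a bond of $\Lambda$. So it is a function of $n_\Lambda$.

For $\Lambda\subset\Lambda'$ we have $g_\Lambda(n)=E\,g_{\Lambda'}(n+S)$, where $S$ is a sum of $\#(\Lambda'\setminus\Lambda)$ independent geometric variables of mean $F(v)$. The second differences of $g_\Lambda$ are thus bounded by $2C_0$ times the total variation distance between $S$ and $S+1$. This distance vanishes as $\Lambda'\uparrow\Z^3$. Hence $g_\Lambda$ is affine, with slope $\lim\alpha_x$, and \eqref{affine} follows from \eqref{linresp}.

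By \eqref{dirG} and \eqref{affine}, the difference in \eqref{affine} with $G=G_s$ and $v=x/N$ tends to zero in measure with respect to $(s,x/N)$. It is also bounded. By \eqref{Lip} and \eqref{tau}, $0\le\alpha_x\le C_0|x/N|^p+o(1)$. Since $\sfj_\delta'$ is positive only on $(\delta,2\delta)$, \eqref{claim} follows from \eqref{adj}.
\end{proof}

\subsection{Local equilibrium}

Let $\mathscr T$ be the set of smooth functions on $\R^3$ which are constant near $0$ and constant near infinity. Fix $\phi\in\mathscr T$ and a compact neighbourhood $\cA\subset\Rs$ of the support of $\nabla\phi$. The drift term in \eqref{lin} is
\[
\mathsf b^N(\eta)=\frac2N\sum_b\sfB_b(n_b)\nabla_b\phi .
\]
Let $\bar h(s)=h(s\wedge\max_\cA\overline F)$. The letter $\mathsf Q$ will run over the cubes of a grid of mesh $\kappa$ which meet the support of $\nabla\phi$.

\begin{lemma}\label{le:loceq}
For dominated initial laws,
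\[
\lim_{\kappa\downarrow0}\limsup_{N\to\infty}\ \E\int_0^T\Big|\mathsf b^N(\eta_t)-\sum_{\mathsf Q}\bar h\big(\kappa^{-3}\pi^N_t(\mathsf Q)\big)\int_{\mathsf Q}v\cdot\nabla\phi\,\d v\Big|\,\d t=0 .
\]
\end{lemma}

\begin{proof}
Let $\nu_1$ be the product of the geometric laws with ratios $e^{-1-|x|^2/(2N^2)}$, $x\in\Z^3$. It is reversible, and $-\log\nu_1(\eta_0)\le CN^3$. So the initial relative entropy is at most $CN^3$.

Let $\bar\mu$ be the average over $t\in[0,T]$ of the law of $\eta_t$. The entropy inequality and the convexity of the Dirichlet form \cite[Section 5.2]{KL} give
\[
\sum_b E_{\nu_1}\big[(\sqrt\varphi-\Pi_b\sqrt\varphi)^2\big]\le CN,\qquad \varphi=\d\bar\mu/\d\nu_1 .
\]
The square root of the $b$-th term bounds $\|\bar\mu-\bar\mu\Pi_b\|$, up to a constant. Let $\Pi_b^0$ be the uniform redistribution on $b$. Then $\|\bar\mu\Pi_b-\bar\mu\Pi_b^0\|\le C\eps_bE_{\bar\mu}n_b$. By the Cauchy--Schwarz inequality,
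\begin{equation}\label{db}
\sum_{b\subset N\cA}d_b\le CN^2,\qquad d_b:=\|\bar\mu-\bar\mu\Pi^0_b\| .
\end{equation}

Exchanging the two occupation numbers on $b$ leaves $\bar\mu\Pi_b^0$ invariant, so it changes $\bar\mu$ by at most $2d_b$. The exchange of two arbitrary sites is a product of such exchanges along a path, each bond being used at most twice. It changes $\bar\mu$ by at most $4\sum d_b$, summed over the path. We use paths which adjust one coordinate at a time. Averaging over pairs of sites in $N\mathsf Q$ and then over $\mathsf Q$, we see from \eqref{db} that this change is at most $C\kappa$ on average.

Choose $\mathsf Q$ uniformly and $\eta$ with law $\bar\mu$. Let $\mathsf P(j)$ be the fraction of the sites $x\in N\mathsf Q$ with $\eta(x)=j$. Let $\mathsf P_i(j,k)$ be the fraction with $\eta(x)=j$ and $\eta(x+e_i)=k$. Put
\[
\Xi=\mathsf P_i(j,k)-\mathsf P(j)\mathsf P(k),\qquad \Xi'=\mathsf P_i(j+1,k)-\mathsf P_i(j,k+1).
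\]
Both change by $o(1)$ when two sites are modified. Now $\Xi^2$ is the average over $x,y\in N\mathsf Q$ of
\[
\Xi\;\1\{\eta(x)=j\}\big(\1\{\eta(x+e_i)=k\}-\1\{\eta(y)=k\}\big).
\]
Exchanging $x+e_i$ and $y$ reverses the sign of the bracket, so $E\,\Xi^2\le C\kappa+o(1)$. Expanding $\Xi'^2$ in the same way and replacing $\bar\mu$ by $\bar\mu\Pi_b^0$ gives $E\,\Xi'^2=o(1)$.

Consider a limit in law of $(\mathsf P,\mathsf P_1,\mathsf P_2,\mathsf P_3)$ as $N\to\infty$ and then $\kappa\to0$. By \eqref{UI}, $\mathsf P$ is a probability with integrable second moment, and its mean $m$ is the limit of $\kappa^{-3}\pi^N(\mathsf Q)$. By \eqref{upper}, $m\le\max_\cA\overline F$. We have shown that $\mathsf P_i=\mathsf P\otimes\mathsf P$ and $\mathsf P(j+1)\mathsf P(k)=\mathsf P(j)\mathsf P(k+1)$. So $\mathsf P$ is geometric, and
\begin{equation}\label{hm}
\sum_{j,k}\tfrac16(j+k)(j+k+2)\,\mathsf P_i(j,k)=h(m)=\bar h(m).
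\end{equation}
Finally, let $b=\{x,x+e_i\}$ and $v=x/N$. If $n_b\le K$, then \eqref{B} gives
\[
2N^2\sfB_b(n_b)\nabla_b\phi=\tfrac16n_b(n_b+2)\,v_i\partial_i\phi(v)+o(1).
\]
In all cases the left hand side is bounded in absolute value by $C\max_{y\in b}H_N(\eta(y))$. By \eqref{UI} the bonds with $n_b>K$ are negligible as $K\to\infty$, and \eqref{hm} concludes the proof.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Kato's inequality across the condensate}\label{ss:uniq}

We begin with some standard facts about narrowly continuous curves of constant mass which satisfy \eqref{sol1}. Interior parabolic estimates show that $f$ is smooth for $t>0$, $v\neq0$. Applying them to $\delta^2f(t_1+\delta^2t,\delta v)$ gives
\begin{equation}\label{grad}
|\nabla f|\le C(t_0)\,r^{-3}\qquad\text{for }t\ge t_0>0,\ r\le1 .
\end{equation}
By a localized Duhamel formula, $f_t\to f_0$ in $L^1_{\rm loc}(\Rs)$ as $t\downarrow0$. With the bound on $r^2f$ and tightness, it follows that $t\mapsto\rho_t$ is continuous in $\mathscr X$.

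Let $f_1$ be a solution or subsolution, $f_2$ a solution, $z=(f_1-f_2)_+$ and $b=1+f_1+f_2$. Kato's inequality reads
\begin{equation}\label{kato}
\frac{\d}{\d t}\int\phi\,z\,\d v\le\int z\,(\Delta\phi-b\,v\cdot\nabla\phi)\,\d v .
\end{equation}
It holds for $\phi\ge0$ vanishing near $0$, with $\phi$, $r|\nabla\phi|$ and $\Delta\phi$ bounded, because a cut-off at radius $n$ costs at most $C\iint_{r>n}z$. The same cut-off shows that there is no flux of mass at infinity. The minimum of a test function and a constant is also admissible.

To reach the origin we multiply $\phi$ by $\vartheta(r/\delta')$, where $\vartheta$ is nondecreasing, zero on $[0,1]$ and one on $[2,\infty)$. The drift term falling on $\vartheta$ is nonpositive. If $\phi$ behaves like $r^s$ near $0$, the other new terms are at most
\begin{equation}\label{cut}
C\,\delta'^{\,s-2}\iint_{B_{2\delta'}}z\,\d v\,\d t .
\end{equation}
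From now on $\bar f$ denotes the spherical mean of $f$.

\begin{lemma}[Isotropy near the origin]\label{le:iso}
Every condensate solution satisfies $\int_0^T\!\int r^{-2}|f-\bar f|\,\d v\,\d t<+\infty$.
\end{lemma}

\begin{proof}
Let $e$ be a unit vector, $\sigma_e$ the reflection in $e^\perp$, and $Y=(v\cdot e)_+/r$. Then $f\circ\sigma_e$ is a solution, so \eqref{kato} holds for $z=|f-f\circ\sigma_e|$, with $b\ge z$. Since $z=0$ on $e^\perp$, we may take
\[
\phi=Y\,\frac r{r+\delta}\,\vartheta(r/\delta').
\]
On $\{Y>0\}$ we have $\Delta Y=-2Y/r^2$, whence $\Delta\big(Y\frac r{r+\delta}\big)\le-2Y/(r+\delta)^2$. The function $Z(t,r)=\int_{\partial B_r}zY$ is bounded, and $\int_{\partial B_r}z^2Y\ge Z^2/(\pi r^2)$. If $\mass$ is the total mass, we obtain
\[
\iint\vartheta(r/\delta')\Big[\frac{2Z}{(r+\delta)^2}+\frac{\delta\,Z^2}{\pi r(r+\delta)^2}\Big]\d r\,\d t\le\mass+\frac{C}{\delta\,\delta'}\int_0^T\!\!\int_{\delta'}^{2\delta'}Z\,\d r\,\d t .
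\]
The right hand side is bounded as $\delta'\to0$, so $\int_0^T\!\int_0^1Z^2/r<\infty$. By the Cauchy--Schwarz inequality the last term then tends to zero. Letting $\delta'\to0$ and then $\delta\to0$ gives $\iint Z/r^2\le\mass/2$.

We now integrate over $e$. If $e$ has density proportional to $(v\cdot e)_+$ on the unit sphere of $\R^3$, then $\sigma_ev$ is uniform on $\partial B_r$. Jensen's inequality concludes the proof.
\end{proof}

Let $\rho^1,\rho^2$ be condensate solutions, and put $w=f_1-f_2$, $\alpha=a_1-a_2$. Then
\[
\partial_t\bar w=\Delta\bar w+\dv(v\,\bar b\,\bar w)+\mathsf s,\qquad
\mathsf s=\dv\big(v\,(V_1-V_2)\big),\qquad V_i=\overline{(f_i-\bar f_i)^2}.
\]
By \eqref{grad}, on $[t_0,T]\times B_1$,
\begin{equation}\label{source}
V_1+V_2+|\mathsf s|\le Cr^{-2}\sum_{i=1,2}\overline{|f_i-\bar f_i|},
\end{equation}
and the right hand side is integrable by Lemma \ref{le:iso}. For $\delta<\frac12$ let $\zeta=\zeta_\delta:=1-\vartheta(r/\delta)$.

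\begin{lemma}[The radial inequality]\label{le:rad}
The function $D(t)=\alpha_++\int\zeta\,\bar w_+\,\d v$ satisfies, in the sense of distributions on $(t_0,T)$,
\[
D'\le\int\bar w_+\,(\Delta\zeta-\bar b\,v\cdot\nabla\zeta)\,\d v+\int\zeta|\mathsf s|\,\d v .
\]
\end{lemma}

\begin{proof}
The function $u=\zeta\bar w$ solves $\partial_tu=\Delta u+\dv(v\bar bu)+S$ on $\Rs$, with the integrable source
\[
S=\zeta\mathsf s-2\nabla\zeta\cdot\nabla\bar w-\bar w\,\Delta\zeta-\bar b\,\bar w\,v\cdot\nabla\zeta .
\]
After an integration by parts, it suffices to prove that $D'\le\int_{\{u>0\}}S$.

Let $\mu_t=u_t\Leb+\alpha_t\delta_0$ and $W(t,r)=\mu_t(\overline B_r)$. This function is continuous, Lipschitz in $r$, smooth for $r>0$, and constant in $r$ for $r\ge2\delta$. By conservation of mass, for a.e.\ $t$ and all $r>0$,
\begin{equation}\label{W}
\partial_tW=W''+\frac{r^2\bar b-2}{r}\,W'+\int_{B_r}S .
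\end{equation}
Here we used $\int_{B_r}\mathsf s=4\pi r^3(V_1-V_2)$, which holds whenever the functions in \eqref{source} are integrable in $v$.

For $0\le r_1\le\dots\le r_n\le1$ let $\Psi_n=\sum_{i=1}^n(-1)^{n-i}W(t,r_i)$. This is $\mu_t(A)$ for a union $A$ of shells and possibly a ball. Put $D_0=0$ and $D_n=\max(D_{n-1},\max\Psi_n)$. These continuous functions of $t$ increase to $D$, uniformly by Dini's theorem. For $\kappa>0$ put
\[
g_\kappa(t)=\sqrt\kappa+\int\big[(S+u/\sqrt\kappa)_+-u_+/\sqrt\kappa\,\big]\,\d v .
\]
If $\mu_t(A)\ge D-\kappa$, then $\int_AS\le g_\kappa$. Since $S=0$ a.e.\ on $\{u=0\}$, we have $g_\kappa\to\int_{\{u>0\}}S$ in $L^1(t_0,T)$ as $\kappa\to0$. We claim that, in the sense of distributions,
\begin{equation}\label{Dn}
D_n'\le\|S\|_{L^1}\ \text{ on }\{D_n>D_{n-1}\},\qquad D_n'\le g_\kappa\ \text{ on }\{D_n>\max(D_{n-1},D-\kappa)\}.
\end{equation}

Fix $t_*$ with $D_n(t_*)>D_{n-1}(t_*)$ and let $\sigma=(-1)^{n-1}$. For $t$ near $t_*$ and small $\eps$, consider the maximum $D_n^\eps(t)$ of $\Psi_n+\eps\sqrt{r_1}$. At a maximum point $\Psi_n\ge D_{n-1}+c$, with $c>0$ independent of $t$ and $\eps$. So the radii are distinct and $\sigma W(t,r_1)\ge c$. As $W$ is Lipschitz in $r$, we also have $r_1\ge c'\eps^2$. Hence $D_n^\eps$ is Lipschitz, and at a.e.\ time its derivative is $\partial_t\Psi_n$ at a maximum point.

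We evaluate $\partial_t\Psi_n$ by \eqref{W}. The source terms add up to $\int_AS$. For $i\ge2$ the derivatives of $W$ at $r_i$ give a nonpositive contribution. At $r_1$, either $W'=W''=0$, or $\sigma W'=-\frac\eps2r_1^{-1/2}$ and $\sigma W''\le\frac\eps4r_1^{-3/2}$. In the second case the contribution is at most
\begin{equation}\label{r1}
\tfrac\eps4\,r_1^{-3/2}\big(5-2r_1^2\,\bar b\big).
\end{equation}
This is $O(\eps)$ when $r_1$ is bounded away from zero, which is the case if $\sigma\alpha(t_*)\le0$. Suppose that $\sigma\alpha(t_*)>0$ and that $r_1$ is small. If $\sigma=1$, then $a_1(t_*)>0$, so $r_1^2\bar f_1\ge\frac32$ by \eqref{sol2}. Moreover $W'<0$, that is, $\bar f_2>\bar f_1$. Hence $r_1^2\bar b\ge3$ and \eqref{r1} is negative. The case $\sigma=-1$ is symmetric. Thus $(D_n^\eps)'\le\int_AS+C\eps$, and \eqref{Dn} follows as $\eps\to0$.

Next, $D_n-\int_{t_0}^t\|S\|_{L^1}$ is nonincreasing. This follows by induction from \eqref{Dn}, splitting a given interval at the last time when $D_n=D_{n-1}$. Therefore $D_n$ has a derivative $\dot D_n$ almost everywhere, and its increments are bounded above by the integrals of $\dot D_n$.

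Take $n$ so large that $D_n>D-\kappa$. For a.e.\ $t$ we have $\dot D_n(t)=\dot D_m(t)$, where $m$ is the smallest index with $D_m(t)=D_n(t)$. So $\dot D_n\le g_\kappa$, by \eqref{Dn} if $m\ge1$ and by taking $A=\emptyset$ if $m=0$. Let $n\to\infty$ and then $\kappa\to0$.
\end{proof}

\begin{proposition}[Contraction]\label{prop:contr}
For any two condensate solutions, $t\mapsto\|(\rho^1_t-\rho^2_t)_+\|$ is nonincreasing.
\end{proposition}

\begin{proof}
Add Lemma \ref{le:rad} to \eqref{kato} with $\phi=1-\zeta$. On the support of $\nabla\zeta$,
\[
|\Delta\zeta|\,|w_+-\bar w_+|+|v\cdot\nabla\zeta|\,|b\,w_+-\bar b\,\bar w_+|\le Cr^{-2}\sum_i|f_i-\bar f_i| .
\]
With \eqref{source}, the increase of $\alpha_++\int(\zeta\bar w_++(1-\zeta)w_+)$ on any subinterval of $[t_0,T]$ is at most $C\sum_i\iint_{B_{2\delta}}r^{-2}|f_i-\bar f_i|$. This vanishes as $\delta\to0$, by Lemma \ref{le:iso}. Finally let $t_0\to0$.
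\end{proof}

\subsection{Identification of the limit and of the condensate}\label{ss:limit}

The particle system yields the condition at the origin in an integrated form. The next lemma makes it pointwise.

\begin{lemma}\label{le:bc}
Let $f\geq0$ satisfy \eqref{sol1}, and assume that $\int_s^{s'}\!\int r^{p-2}(\fc-f)_+<+\infty$, where $0<s'-s\le\frac12$. Then
\begin{equation}\label{lower}
r^2f_t(v)\ge2-r\sqrt{2/(t-s)}\qquad\text{for }s<t\le s' .
\end{equation}
\end{lemma}

\begin{proof}
For radial functions, $u=r^2f$ solves $\partial_tu=\big(u'+u(u-2)/r+ru\big)'$. Let $R=\sqrt{(t-s)/2}\le\frac12$ and $u=2-r/R$. Where $u>0$, the right hand side is at least $R^{-2}-2$, while $\partial_tu\le\frac12R^{-2}$. So $\underline f=u_+/r^2$ is a subsolution. Also $\underline f\le\fc$, since $\fc\ge2/r^2-\frac12$.

Let $z=(\underline f-f)_+\le(\fc-f)_+$, $s<t_1<t$ and $\delta\le R(t_1)/2$. We apply \eqref{kato} on $[t_1,t]$ with $\phi=\min(1,\sqrt{r/\delta})$. By hypothesis the error \eqref{cut} is $O(\delta'^{\,1/2-p})$. In $B_\delta$ we have $r^2b\ge\frac32$, whence $\Delta\phi-b\,v\cdot\nabla\phi\le0$. Letting $\delta\to0$ gives $\int z_t\le\int\underline f_{t_1}$, which vanishes as $t_1\downarrow s$.
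\end{proof}

\begin{proposition}\label{prop:limit}
For dominated initial laws, every subsequence of $(\pi^N,a^N)$ has a further subsequence which converges in law, uniformly on $[0,T]$, to a limit $(\rho,a)$. Almost surely $\rho_t=f_t\Leb+a_t\delta_0$ is a condensate solution with $f\le\overline F$, and \eqref{lower} holds whenever $a>0$ on $[s,s']$ and $s'-s\le\frac12$.
\end{proposition}

\begin{proof}
\emph{Step 1: the equation away from the origin.} Let $\phi\in\mathscr T$. By \eqref{lin},
\[
\pi^N_t(\phi)-\pi^N_0(\phi)-\int_0^t\big[\pi^N_s(N^2\triangle\phi)-\mathsf b^N(\eta_s)\big]\d s
\]
is a martingale. Let $X_K=N^{-3}\sum_{x\in N\cA}H_N(\eta(x))\1\{\eta(x)>K\}$. The predictable quadratic variation grows at rate at most
\[
CN^{-6}\sum_{x\in N\cA}\eta(x)^2\le CKN^{-3}+CX_K .
\]
By \eqref{UI} the martingale tends to zero uniformly in probability. The integrand is bounded by $CK^2+CX_K$, so \eqref{UI} also shows that $\pi^N(\phi)$ is tight, with continuous limit points.

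Hence $\pi^N$ is tight as a curve of measures on the one-point compactification of $\R^3$. By Skorokhod's theorem we may assume that, along a subsequence, $\pi^N\to\rho$ uniformly in time, almost surely. The other variables of the $N$-th system are realized through their conditional laws given $\pi^N$.

By \eqref{upper}, $\rho_t$ has a density $f_t\le\overline F$ on $\Rs$. By Lemma \ref{le:loceq},
\[
\rho_t(\phi)-\rho_0(\phi)=\int_0^t\!\int\big(f\Delta\phi-h(f)\,v\cdot\nabla\phi\big)\,\d v\,\d s\qquad\text{for all }\phi\in\mathscr T .
\]
Taking $\phi=\vartheta(r/n)$ shows that no mass reaches infinity. So $\rho_t=f_t\Leb+a_t\delta_0$ is narrowly continuous, has constant mass, and satisfies \eqref{sol1}. In particular $a$ is continuous.

\emph{Step 2: the Dirac mass sits in the ground state.} Couple $\eta$ with the stationary process $\xi$, and with the reservoir process $\eta'$ started from $\eta_0\vee\xi_0$. Apply Theorem \ref{thm:abs} to the pair $\xi\le\eta'$. Since $\eta\le\eta'$,
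\[
\E\int_0^{T\wedge\tau}\frac1{N^3}\sum_{0<|x|\le2\delta N}\eta_t(x)\,\d t\le C\delta+C\delta^{2-p}.
\]
In view of \eqref{tau}, $a^N\to a$ in $L^1(0,T)$ in probability. By domination, also $a_0^N\to a_0$. Since $a^N_t\le\pi^N_t(\zeta_\delta)$, we have $\sup_t(a^N_t-a_t)_+\to0$. For uniform convergence it is therefore enough to show the following. For each $\delta$, with probability tending to one,
\begin{equation}\label{persist}
a^N_t\ge a^N_s-C\delta-C\delta^{-2}(t-s)\qquad\text{for all }0\le s\le t\le T .
\end{equation}

Let $z=\eta\wedge\xi$ and $Y=N^{-3}\sum_x\zeta_\delta\,z$. An update of $b$ does not decrease the sum of $z$ over $b$. So the jump of $Y$ is at least
\[
\tfrac12N^{-3}\,\nabla_b\zeta_\delta\,(\nabla_bz^{\rm new}-\nabla_bz).
\]
Here $\nabla_b\zeta_\delta\le0$, and $\nabla_bz^{\rm new}$ has nonpositive mean. The sum of these lower bounds therefore has drift at least $N^{-1}\sum z\,\triangle\zeta_\delta\ge-C\delta^{-2}$. Since $z\le\xi$, its martingale part has variance at most $C_\delta N^{-3}$.

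Moreover $a^N\le Y\le a^N+N^{-3}\sum_{0<|x|\le2\delta N}\xi(x)$. Since $\log E_{\nu_{\rm c}}e^{\xi(x)/(4N^2)}\le|x|^{-2}$, the last term exceeds $C\delta$ with probability at most $e^{-\delta N}$. As in \eqref{tau}, it stays below $C\delta$ on $[0,T]$ with probability tending to one. This proves \eqref{persist}.

\emph{Step 3: the condition at the origin.} Fix rational $s<s'\le T$ (we may take $T$ rational) and $\kappa>0$. Let $\hat\eta\le\xi$ be the coupled reservoir process which at time $s$ is empty off the origin. By Theorem \ref{thm:abs} and \eqref{tau}, the random variables
\[
Z_N=\int_s^{s'}\frac1{N^3}\sum_{x\ne0}|x/N|^{p-2}\,(\xi_t-\hat\eta_t)(x)\,\d t
\]
are bounded in probability.

For a bond at the origin and $n=\lceil\kappa N^3\rceil$ we have $\E(J_\infty-J_n)\le CN^3e^{-\kappa N/2}$. So, with probability tending to one, $J_n=J_\infty$ at every update of such a bond before $T$. If this happens and $a^N\ge\kappa$ on $[s,s']$, then $\hat\eta\le\eta$ off the origin during $[s,s']$. For every continuous $0\le\phi\le r^{p-2}$ with compact support in $[s,s']\times\Rs$ we then have
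\[
\int_s^{s'}\frac1{N^3}\sum_x\phi\,(\xi_t-\eta_t)\,\d t\le Z_N .
\]
The left hand side converges in probability to $\iint\ph\/(\fc-f)$. Taking the supremum over a countable dense set of functions $\phi$, we find that $\int_s^{s'}\!\int r^{p-2}(\fc-f)_+$ is finite almost surely on $\{\min_{[s,s']}a>\kappa\}$.

Lemma \ref{le:bc} and the continuity of $a$ give \eqref{lower}. Together with $f\le\overline F$, this implies \eqref{sol2}.
\end{proof}

\subsection{Existence and convergence}\label{ss:conv}

\begin{proof}[Proof of Theorem \ref{thm:wp}]
Let first $f_0$ be bounded with compact support. Put $\lfloor a_0N^3\rfloor$ particles at the origin, and take independent geometric occupation numbers elsewhere, whose means are the cell averages of $f_0$. After replacing the configuration by the empty one on an event of vanishing probability, these laws are dominated. By Proposition \ref{prop:limit} there is a condensate solution with datum $\rho_0$, for arbitrarily large $T$.

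By Proposition \ref{prop:contr} it is unique, and it defines maps $\sfS_t$ satisfying (i) on a dense subset of $\mathscr X$. They extend uniquely to $\mathscr X$. Comparing an arbitrary condensate solution with those issued from the dense subset gives $\rho_t=\sfS_t\rho_0$. Applied to time shifts, this gives the semigroup property.

If $(1+r)^3f_0$ is bounded, approximate $f_0$ by $f_0\1_{B_R}$. The corresponding solutions converge uniformly in $\mathscr X$. The bound $\overline F$ and the estimate \eqref{lower} do not depend on $R$, so they hold for the limit. Hence the limit is a condensate solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hydro}]
Discarding an event of vanishing probability, we may assume that there are at most $CN^3$ particles. Let $\zeta^N$ be independent of $\eta_0$, with independent geometric occupation numbers of means $M(1+|x/N|)^{-3}\1_{\{|x|\le RN\}}$. Put $\tilde\eta_0=\eta_0\wedge\zeta^N$ off the origin and $\tilde\eta_0(0)=\eta_0(0)$. These laws are dominated.

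Fix $\kappa>0$. For $x\neq0$,
\[
(\eta_0-\tilde\eta_0)(x)\le(\eta_0(x)-K)_++\eta_0(x)\,\1\{\zeta^N(x)<K\}.
\]
We choose $R$ by tightness, then $K$ by \eqref{UI0}, and then $M$, so that $N^{-3}\E\sum(\eta_0-\tilde\eta_0)\le\kappa$ for large $N$. Under the coupling, the $\ell^1$ distance between $\eta_t$ and $\tilde\eta_t$ does not increase.

By Proposition \ref{prop:limit} and Theorem \ref{thm:wp}, every limit point of $(\tilde\pi^N,\tilde a^N)$ consists of a curve $\sfS_t\tilde\rho_0$ and its mass at the origin. The possibly random datum satisfies $\tilde\rho_0\le\rho_0$ and $\E\|\rho_0-\tilde\rho_0\|\le\kappa$. By Theorem \ref{thm:wp}(i),
\[
\limsup_{N\to\infty}\ \E\sup_{t\le T}\Big(\mathsf d\big(\pi^N_t,\sfS_t\rho_0\big)+|a^N_t-a_t|\Big)\le4\kappa .\qedhere
\]
\end{proof}

\subsection{Asymptotic properties}\label{ss:asy}

\begin{proof}[Proof of Corollary \ref{cor:cond}]
By Theorem \ref{thm:wp}(i) we may assume that $f_0$ is bounded and compactly supported. Let $z=(f-\fc)_+$. Proposition \ref{prop:contr}, applied with the stationary solution $\fc\Leb+\mass\delta_0$, shows that $\int z_t$ is nonincreasing.

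Where $z>0$ we have $r^2b\ge r^2\coth(r^2/4)\ge4$. We use \eqref{kato} with $\phi=\min(r^2,n^2)$, for which the error \eqref{cut} vanishes, and let $n\to\infty$. This gives
\[
2t\int z_t\le2\int_0^t\!\int z\le\int r^2z_0\le2\,\mathfrak e .
\]
Hence $a_t\ge\mass-\mc-\int z_t\ge\mass-\mc-\mathfrak e/t$, which is \eqref{condtime}.

For $t>\mathfrak e/(\mass-\mc)$ condition \eqref{sol2} is thus in force. Now let $z=(\fc-f)_+$ and $\phi=r$. The error \eqref{cut} vanishes by \eqref{sol2}, and $z\le\fc$ decays rapidly. Since $b\ge1+\fc\ge2/r^2+\frac12$, we get $\frac{\d}{\d t}\int rz\le-\frac12\int rz$. As $z\le\fc\in L^1$, it follows that $\int z_t\to0$. So $f_t\to\fc$ in $L^1(\R^3)$, and $a_t\to\mass-\mc$ by conservation of mass.
\end{proof}

\end{document}
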